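\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\Delta}
\newcommand{\x}{\boldsymbol{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rmS}{\mathrm{S}}
\newcommand{\bS}{\mathrm{bS}}
\newcommand{\bs}{\mathrm{bs}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\ch}{char}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Set-depth-$\D$ formulas]{Nearly Polynomial Hitting-set for Set-depth-$\D$ Formulas}
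\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a set-depth-$\D$ formula, the product gates of each layer follow a common, hidden partition of the variables. Agrawal, Saha and Saxena gave the first quasi-polynomial hitting-set for such formulas. The best size known since is $s^{O(\log s)}$ for formulas of size $s$, even in the case $\D=3$ of set-multilinear depth-$3$ circuits.

We construct a hitting-set of size $s^{O(\D\log\log s)}$, over any field. At constant depth the size is \emph{polynomial} if the sum gates above the bottom sum layer have fanin at most $2^{(\log s)^{1-\epsilon}}$. If $\D$ is odd, or the characteristic is zero or large, it stays polynomial up to fanin $s^{O(1/\log\log s)}$.

The proof isolates one monomial by a short sequence of weight assignments. Its main step is a Littlewood--Offord argument. If a weight separates the small pieces of the differences between monomials, then only polynomially many such pieces survive in the part of minimum weight. The next weight can therefore separate pieces twice as large, at the same cost.
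\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A hitting-set for a class of polynomials is a set of points on which no nonzero member of the class vanishes identically. Constructing one is the blackbox form of polynomial identity testing (PIT). For sparse polynomials this can be done in polynomial time \cite{KS01}. A natural next case is a sum of products of sparse polynomials, where all the products split the variables in the same unknown way. Nesting this operation gives the \emph{set-depth-$\D$} formulas of Agrawal, Saha and Saxena \cite{ASS13}. They have a polynomial time whitebox test \cite{RS05}. For size $s$ and $H$ product layers, the main blackbox bounds are:
\begin{itemize}
\item $\exp(O((2H^2\log s)^{H+1}))$, by rank concentration \cite{ASS13};
\item $s^{O(\log s)}$, by the hitting-set of Agrawal, Gurjar, Korwar and Saxena \cite{AGKS15} for read-once oblivious branching programs (ROABPs) of unknown variable order, which followed \cite{FS13,FSS14}.
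\end{itemize}
For ROABPs of subpolynomial width, Guo and Gurjar \cite{GG20} save a further factor of at most $O(\log\log s)$ in the exponent.

Two neighbouring classes have much smaller hitting-sets. Polynomials with a small ROABP in \emph{every} variable order are hit by $s^{O(\log\log s)}$ points \cite{FSS14,GKS17}. Polynomials with a small space of partial derivatives are hit by $s^{O(1)}$ points in characteristic zero \cite{BLM26}. Neither class contains the set-depth-$3$ formula $(x_1+y_1)\cdots(x_n+y_n)$.

\smallskip\noindent\textbf{Set-multilinear depth-$3$ circuits:}
This is the model $\sum_{i\le k}\prod_{j\le d}f_{i,j}(\x_{X_j})$ with linear $f_{i,j}$, which goes back to Nisan and Wigderson \cite{NW97}. It already shows the difficulty. Gurjar, Korwar and Saxena \cite{GKS17} find a cheap shift after which such a circuit has a monomial on $O(\log k)$ variables. But searching for that monomial costs $n^{O(\log k)}$, and the faster search of \cite{FSS14} needs a small ROABP in an order chosen by the tester. It is left open in \cite[Section 1]{GKS17} whether the cheaper shift leads to a smaller hitting-set.

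\smallskip\noindent\textbf{Our contribution: From $\log s$ to $\log\log s$ -}
We bring the exponent down to $O(\log\log s)$ at every constant depth, with all the partitions unknown. For a wide range of fanins we bring it down to a constant. A constant exponent in general was asked for in \cite{ASS13}, and we do not reach it when the fanin is as large as $s^{\Omega(1)}$.

\smallskip\noindent\textbf{Technique and its sources -}
We assign weights to the variables, keep the monomials of least weight, and repeat until one monomial is left. Each round has to satisfy only polynomially many constraints. This plan is that of basis isolation \cite{AGKS15} and of Fenner, Gurjar and Thierauf \cite{FGT16}, where it takes logarithmically many rounds. The new ingredient is Theorem \ref{thm:pieces}, which disposes of a whole product layer, of any fanin, in $O(\log\log s)$ rounds.

Its proof uses two classical ideas in elementary forms. Random subset sums are anti-concentrated when there are no short additive relations, as in Hal\'asz \cite{Hal77}. Small sets can be counted by a random separation, as in proofs of the set-pair inequality of Bollob\'as \cite{Bol65}. The schedule of rounds resembles the gradually increasing independence of \cite{CRSW13}. Taking longer steps when the rank is small is also a feature of \cite{GG20}.

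\subsection{Our results}\label{sec:results}

We use the model of \cite{ASS13}. A formula $C$ over a field $\F$, in variables $\x=(x_1,\ldots,x_n)$, has $\D$ alternating layers of $\Sigma$ and $\Pi$ gates, starting with a $\Sigma$-gate at the top. Its \emph{height} $H=\lfloor\D/2\rfloor\ge1$ is the number of $\Pi$-layers. A $\Pi$-layer \emph{respects} a partition of $[n]$ if, for each of its gates, the children take their variables from distinct parts, one part per child. We call $C$ \emph{set-depth-$\D$}, or \emph{set-height-$H$}, if each $\Pi$-layer respects some partition. When $\D$ is even, the last $\Pi$-layer is exempt and computes arbitrary monomials.

Let $s\ge4$ bound both $n$ and the number of gates, inputs included. Let $k\ge3$ bound the \emph{$\Sigma$-fanin}, which is the largest fanin of a $\Sigma$-gate outside the last $\Sigma$-layer. One may always take $k=s$. Logarithms are to base $2$. Put
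\begin{equation}\label{eqn:params}
\kappa:=\min\{s,\,k^H+1\},\qquad
\rho:=1+\frac{\log\log\kappa}{\log(2\log s/\log\kappa)}\ \le\ 1+\log\log s .
\end{equation}
The generators are given only $n,s,H,k$. As in \cite{ASS13}, the points may lie in an extension of $\F$ if $\F$ is too small.

\begin{theorem}[Main]\label{thm:main}
Over any field, a hitting-set for set-height-$H$ formulas of size $s$ can be constructed in time $s^{O(H\log\log s)}$. For $\Sigma$-fanin $k$, the time is $s^{O(H\rho)}$.
\end{theorem}

\noindent\emph{Remarks.}
1. This beats $s^{O(\log s)}$ for all $H=o(\log s/\log\log s)$.\\
2. If $\kappa\le2^{(\log s)^{1-\epsilon}}$ then $\rho\le1/\epsilon$. So, for constant $H$ and $\epsilon>0$, the time is polynomial whenever $k\le2^{(\log s)^{1-\epsilon}}$. The fanin of the products and of the bottom sums is unrestricted.

\smallskip
With some more work, the factor $\log\log$ can be charged to the fanin alone.

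\begin{theorem}[Dependence on the fanin]\label{thm:fanin}
Suppose that $\D$ is odd, or that $\ch(\F)$ is zero or greater than $s$. Then a hitting-set for set-depth-$\D$ formulas of size $s$ and $\Sigma$-fanin $k$ can be constructed in time $s^{O(H)}\kappa^{O(H\log\log\kappa)}$.
\end{theorem}

At constant depth this is polynomial for $k\le s^{O(1/\log\log s)}$. For set-multilinear depth-$3$ circuits it is $\poly(n)\cdot k^{O(\log\log k)}$, over every field.

The proofs use only certain rank bounds, and so apply to other models too. The next one was handled in \cite{ASS13} in time $s^{O(\log^2s)}$, in zero or large characteristic.

\begin{corollary}[Set-depth-$3$ with powers]\label{cor:powers}
Consider the formulas $\sum_i\prod_jf_{i,j}(\x_{X_j})^{e_{i,j}}$ of size $s$, where the $X_j$ form an unknown partition of $[n]$ and each $f_{i,j}$ is a sum of univariates. Over any field, a hitting-set for them can be constructed in time $s^{O(\log\log s)}$.
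\end{corollary}

\subsection{Organization}

Section \ref{sec:basics} replaces formulas by rank conditions and outlines the argument. Section \ref{sec:pieces} proves the combinatorial theorem about one round. Section \ref{sec:level} iterates it to handle one product layer. Section \ref{sec:hitting} assembles the hitting-sets. Routine proofs are in the appendix. Constants are not optimized.

\section{The basics}\label{sec:basics}

Throughout, $4\le\kappa\le s$ and $n\le s$, and $\rho$ is given by \eqref{eqn:params}. All polynomials in $\x$ have degree at most $s$.

\subsection{Polynomials}

The \emph{support} $\rmS(P)\subset\N^n$ of a polynomial $P$ is its set of exponent vectors. The support of a vector space of polynomials is the union of the supports of its elements. For $Y\subseteq[n]$ and $e\in\Z^n$, let $e_Y$ be $e$ with the coordinates outside $Y$ set to zero. The \emph{patterns} of $P$ on $Y$ are the elements of $\rmS_Y(P):=\{e_Y\mid e\in\rmS(P)\}$.

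Write $P=\sum_e f_e(\x_Y)\,\x^e$, where $\x^e$ runs over the monomials in the variables outside $Y$. Define
\[
V_Y(P):=\mathrm{span}_\F\{f_e\}_e,\qquad \rk_Y(P):=\dim V_Y(P).
\]
This is Nisan's rank measure \cite{Nis91}. The space $V_Y(P)$ is the smallest $V\subseteq\F[\x_Y]$ with $P\in V\otimes\F[\x_{[n]\setminus Y}]$, and its support is $\rmS_Y(P)$. In particular,
\begin{equation}\label{eqn:rank-patterns}
\rk_Y(P)\le|\rmS_X(P)|\quad\text{whenever }Y\subseteq X.
\end{equation}

\subsection{Weights and initial forms}

A \emph{weight} is a vector $w\in\N^n$, viewed as the linear map $w(e):=\sum_aw_ae_a$ on $\Z^n$. For $P\ne0$, the \emph{initial form} $\ini_wP$ is the sum of the terms of $P$ of least weight. For a space $V$, let $\ini_wV$ be the span of the initial forms of its nonzero elements. Taking initial forms can only shrink a support.

\begin{lemma}[Initial forms]\label{lem:initial}
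Let $V\subseteq\F[\x_Y]$ be a space. Then $\dim\ini_wV=\dim V$, and $w$ takes at most $\dim V$ values on the support of $\ini_wV$. Moreover, $V_Y(P)\subseteq V$ implies $V_Y(\ini_wP)\subseteq\ini_wV$.
\emph{(Proof in Appendix \ref{app:basics})}
\end{lemma}

Taking $V=V_Y(P)$, we get
\begin{equation}\label{eqn:narrow}
\rk_Y(\ini_wP)\le\rk_Y(P)\qquad\text{and}\qquad
\big|w\big(\rmS_Y(\ini_wP)\big)\big|\le\rk_Y(P).
\end{equation}

Our weights come from the family of Klivans and Spielman \cite{KS01}. Fix a prime $p$ with $s^{578}<p<2s^{578}$. Let $\cW$ consist of the weights $(\alpha^a\bmod p)_{a\in[n]}$ for $0\le\alpha<p$.

\begin{lemma}[Hashing]\label{lem:hash}
Consider at most $s$ subsets of $\{-2s,\ldots,2s\}^n$, each of size at most $s^{288}$. Some $w\in\cW$ is injective on each of them.
\emph{(Proof in Appendix \ref{app:basics})}
\end{lemma}

\subsection{Set-height formulas via ranks}

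Let $\cP_0=\{[n]\},\cP_1,\ldots,\cP_H$ be partitions of $[n]$, each refining the one before. The \emph{blocks} of a part $X\in\cP_{h-1}$ are the parts of $\cP_h$ inside it. A \emph{cut} is a union of some blocks of one part. Let $\cC(H,\kappa,s)$ be the class of polynomials $P$ for which there are such partitions satisfying
\begin{enumerate}
\item $\rk_Y(P)\le\kappa$ for every cut $Y$, and
\item $|\rmS_X(P)|\le s+1$ for every $X\in\cP_H$.
\end{enumerate}

\begin{lemma}[Ranks of formulas]\label{lem:formula}
A set-height-$H$ formula of size $s$ and $\Sigma$-fanin $k$ computes a member of $\cC(H,\kappa,s)$, with $\kappa$ as in \eqref{eqn:params}.
\emph{(Proof in Appendix \ref{app:basics})}
\end{lemma}

\subsection{Proof ideas}

Take $P=\sum_{i\le k}\prod_{j\le d}f_{i,j}(\x_{X_j})$ with sparse $f_{i,j}$, and let $E$ be the support of $\ini_wP$. By \eqref{eqn:narrow}, on each of the $2^d$ cuts $Y$ the numbers $w(e_Y)$, $e\in E$, take at most $k$ values.

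Now choose $Y$ at random. If $e$ and $e'$ differ in many blocks, then $w(e_Y)-w(e'_Y)$ is a random subset sum with many terms. It is unlikely to vanish, provided the terms satisfy no short additive relation. Hence $E$ has no $k+1$ points that are pairwise far apart, and it lies in $k$ small Hamming balls. Excluding longer relations makes the balls smaller.

A priori there are $s^{\Theta(r)}$ relations of length $r$ to exclude, which is too many for one weight in $\cW$. We show that once those of length $r$ are excluded, only $\poly(k)$ of them still concern the surviving monomials. The exponent here does not depend on $r$. Thus only $\poly(k)$ relations of length $2r$ concern the next round. When $r$ reaches about $\log k$, the polynomial is sparse.

\section{Few pieces survive a round}\label{sec:pieces}

This section is purely combinatorial. Let $X=X_1\sqcup\cdots\sqcup X_d$. For $v\in\Z^X$ and $J\subseteq[d]$, write $v_J$ for the restriction of $v$ to $\bigcup_{j\in J}X_j$, padded with zeros. The \emph{block-support} of $v$ is $\bS(v):=\{j\mid v_{\{j\}}\ne0\}$, and $\bs(v)$ is its size. The \emph{distance} between $e$ and $e'$ is $\bs(e-e')$.

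Call $K$ \emph{admissible} if $K=2^m$, where $m\ge2$ is a power of two. For $y\ge4$, the least admissible $K\ge y$ is smaller than $y^2$. Fix an admissible $K$. For $r\in\{1,2,4,\ldots,m\}$ define the integer
\[
\ell_r:=r\,K^{2/r}.
\]
Since $\ell_{2r}/\ell_r=2^{1-m/r}$, these numbers decrease from $\ell_1=K^2$ to $\ell_m=4m$.

Let $E\subset\Z^X$ be finite and nonempty. An \emph{$r$-piece} of $E$ is a vector $(e-e')_J$, where $e,e'\in E$ and $J$ consists of at most $r$ of the $\ell_r$ smallest elements of $\bS(e-e')$. If $\bs(e-e')<\ell_r$, then all elements of $\bS(e-e')$ are eligible. Let $\cK_r(E)$ be the set of $r$-pieces. It contains $0$, and it can only shrink when $E$ shrinks. For $r'\ge r$ we have $\ell_{r'}\le\ell_r$, so an $r'$-piece is a sum of $r'/r$ many $r$-pieces. Therefore
\begin{equation}\label{eqn:power}
|\cK_{r'}(E)|\le|\cK_r(E)|^{r'/r}.
\end{equation}

\begin{theorem}[Few pieces]\label{thm:pieces}
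Suppose that a weight $w$ satisfies:
\begin{enumerate}
\item[(a)] $|\{w(e_J)\mid e\in E\}|\le K$ for every $J\subseteq[d]$;
\item[(b)] $w$ is injective on the difference set $\cK_r(E)-\cK_r(E)$.
\end{enumerate}
Then $|\cK_r(E)|\le K^{18}$ and $|E|\le K^{1+5\ell_r/r}$. In particular, $|E|\le K^{21}$ if $r=m$.
\end{theorem}

For the proof, assume (a) and (b), and write $\ell:=\ell_r$. We shall use
\[
(\ell/r)^r=K^2,\qquad \ell/r\ge4,\qquad 2^r\le K .
\]
Since $0\in\cK_r(E)$, the weight $w$ is also injective on $\cK_r(E)$.

\subsection{A dense random cut: Covering by balls}

\begin{lemma}[Few centres]\label{lem:centres}
There is a set $Z\subseteq E$ of at most $K$ points such that every $e\in E$ is at distance less than $\ell$ from some $c\in Z$.
\end{lemma}

\begin{proof}
Let $Z$ be a maximal subset of $E$ with pairwise distances at least $\ell$. We only need to bound its size.

Take distinct $c,c'\in Z$. Let $v:=c-c'$, and let $I$ be the set of the $\ell$ smallest elements of $\bS(v)$. Choose $J_0\subseteq[d]$ uniformly, and independently choose a uniform $r$-element subset $J_1$ of $I$. The symmetric difference $J:=J_0\triangle J_1$ is a uniform subset of $[d]$, and
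\[
v_J=v_{J_0}+\big(v_{J_1\setminus J_0}-v_{J_1\cap J_0}\big).
\]
Fix $J_0$. The vector in parentheses lies in $\cK_r(E)-\cK_r(E)$. Its block-support is exactly $J_1$, so different choices of $J_1$ give different vectors. By (b), at most one choice gives $w(v_J)=0$. Thus, for uniform $J$,
\[
\Pr\big[w(c_J)=w(c'_J)\big]\le\binom{\ell}{r}^{-1}\le(r/\ell)^r=K^{-2}.
\]
Suppose $Z$ contained $K+1$ points. As $\binom{K+1}{2}<K^2$, some $J$ would give them $K+1$ distinct values $w(c_J)$. This contradicts (a).
\end{proof}

\subsection{A sparse random cut: Counting inside a ball}

For $c\in Z$ define
\[
\cL_c:=\{(e-c)_I\mid e\in E,\ \bs(e-c)<\ell,\ I\subseteq[d],\ |I|\le r\}\ \subseteq\ \cK_r(E).
\]

\begin{lemma}[Few local pieces]\label{lem:local}
$|\cL_c|\le K^5$.
\end{lemma}

\begin{proof}
For each $z\in\cL_c$ fix a representation $z=(e-c)_I$ as in the definition, with $I\subseteq\bS(e-c)$. Form $J\subseteq[d]$ by including each index independently with probability $\theta:=r/\ell\le1/4$. Say that $J$ \emph{catches} $z$ if $J\cap\bS(e-c)=I$. Since $1-\theta\ge4^{-\theta}$, this has probability at least
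\[
\theta^r(1-\theta)^\ell\ \ge\ K^{-2}4^{-r}\ \ge\ K^{-4}.
\]
If $J$ catches $z$, then $w(z)=w(e_J)-w(c_J)$. For a fixed $J$, the right side takes at most $K$ values by (a). As $w$ is injective on $\cL_c$, no $J$ catches more than $K$ vectors. Taking expectations gives $|\cL_c|K^{-4}\le K$.
\end{proof}

\subsection{Pieces between two balls: Finishing Theorem \ref{thm:pieces}}

\begin{proof}[Proof of Theorem \ref{thm:pieces}]
By Lemma \ref{lem:centres}, every $e\in E$ is the sum of some $c\in Z$ and $\ell/r$ elements of $\cL_c$. Lemma \ref{lem:local} now gives $|E|\le K\cdot K^{5\ell/r}$.

Next consider an $r$-piece $(e-e')_J$. Choose $c,c'\in Z$ at distance less than $\ell$ from $e,e'$ respectively. Then
\[
(e-e')_J=(e-c)_J-(e'-c')_J+(c-c')_J .
\]
There are at most $K^2$ pairs $(c,c')$. Given the pair, the first two terms lie in $\cL_c$ and $\cL_{c'}$, so together they have at most $K^{10}$ possibilities.

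The third term is determined by $J\cap\bS(c-c')$. We claim that this set lies among the $3\ell$ smallest elements of $\bS(c-c')$. Otherwise some $j\in J$ has at least $3\ell$ predecessors in $\bS(c-c')$. Fewer than $2\ell$ of them lie in $\bS(e-c)\cup\bS(e'-c')$, and all the others lie in $\bS(e-e')$. So $j$ has more than $\ell$ predecessors in $\bS(e-e')$, contrary to the definition of a piece. Hence the number of possibilities for the third term is at most
\[
\sum_{i\le r}\binom{3\ell}{i}\le(9\ell/r)^r\le16^rK^2\le K^6 .
\]
Altogether $|\cK_r(E)|\le K^{2+10+6}$.
\end{proof}

\section{Settling a product layer}\label{sec:level}

A \emph{level} is a family $\cX$ of disjoint nonempty subsets of $[n]$, each partitioned into blocks. A nonzero polynomial $P$ is \emph{ready} for $\cX$ if
\begin{itemize}
\item $\rk_Y(P)\le\kappa$ whenever $Y$ is a union of blocks of one $X\in\cX$, and
\item $P$ has at most $s+1$ patterns on every block.
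\end{itemize}
Readiness is inherited by initial forms, by \eqref{eqn:narrow}. A sequence of weights \emph{settles} $\cX$ if, after taking initial forms with respect to them in turn, at most $\rk_X(P)$ patterns remain on each $X\in\cX$. Note that $\rk_X(P)\le\kappa$.

\begin{theorem}[Few rounds suffice]\label{thm:level}
If $P$ is ready for $\cX$, then some sequence of $O(\rho)$ weights from $\cW$ settles $\cX$. Its length depends only on $s$ and $\kappa$.
\end{theorem}

\subsection{The first and the last round}

\begin{lemma}[End rounds]\label{lem:ends}
Let $P$ be ready for $\cX$, and let $K$ be admissible with $\kappa\le K\le s^2$.
\begin{enumerate}
\item There is $w\in\cW$ such that, for all $X\in\cX$, the set $E:=\rmS_X(\ini_wP)$ satisfies $|\cK_1(E)|\le K^{18}$ and $\log|E|\le K^4$.
\item If $|\rmS_X(P)|\le K^{21}$ for all $X\in\cX$, then a single $w\in\cW$ settles $\cX$.
\end{enumerate}
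\end{lemma}

\begin{proof}
(1) A nonzero $1$-piece is a difference of two patterns on one block. So $|\cK_1(\rmS_X(P))|\le1+s(s+1)^2\le s^4$. Lemma \ref{lem:hash} gives a $w$ that is injective on the difference set of $\cK_1(\rmS_X(P))$, for every $X$. The smaller set $E$ then satisfies hypothesis (b) of Theorem \ref{thm:pieces} with $r=1$. It satisfies (a) by \eqref{eqn:narrow}. The theorem gives both bounds, as $(1+5K^2)\log K\le K^4$ for $K\ge4$.

(2) By Lemma \ref{lem:hash}, choose $w$ injective on every $\rmS_X(P)$. Then apply \eqref{eqn:narrow} with $Y=X$.
\end{proof}

\subsection{Induction ($r$ to $Br$)}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Let $K=2^m$ be the least admissible number with $K\ge\kappa$. Let $B$ be the least power of two with $B\ge2\log s/\log\kappa$. Then $K<\kappa^2$, $B\ge2$ and $K^B\le s^8$.

We repeatedly replace $P$ by an initial form, maintaining a value $r$ such that
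\begin{equation}\label{eqn:invariant}
|\cK_r(\rmS_X(P))|\le K^{18}\quad\text{for all }X\in\cX .
\end{equation}
Lemma \ref{lem:ends}(1) achieves this for $r=1$.

Suppose it holds for some $r<m$, and let $r':=\min\{Br,m\}$. By \eqref{eqn:power},
\[
|\cK_{r'}(\rmS_X(P))|\le K^{18B}\le s^{144}.
\]
Pieces have entries in $[-s,s]$. So Lemma \ref{lem:hash} gives a $w\in\cW$ that is injective on the difference set of $\cK_{r'}(\rmS_X(P))$, for every $X$. Consider $E:=\rmS_X(\ini_wP)$. It is a subset of $\rmS_X(P)$, so it satisfies (b) for $r'$. It satisfies (a) by \eqref{eqn:narrow}. Theorem \ref{thm:pieces} gives \eqref{eqn:invariant} for $\ini_wP$ and $r'$.

We reach $r=m$ after $\lceil\log m/\log B\rceil=O(\rho)$ such rounds. In the last of them, Theorem \ref{thm:pieces} also gives $|E|\le K^{21}$. Lemma \ref{lem:ends}(2) finishes the proof.
\end{proof}

\subsection{Cheaper rounds in low degree}

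The rest of this section is needed only for Theorem \ref{thm:fanin}. From now on, $K=2^m$ is the least admissible number with $K\ge\max\{\kappa,\log s\}$. Thus $K\le s^2$. Put
\begin{equation}\label{eqn:Lambda}
\Lambda:=s\cdot K^{\log\log K}\ \le\ s^{O(1)}\kappa^{O(\log\log\kappa)} .
\end{equation}

When the degree on each $X$ is small, a round can use weights of size $\poly(K)$. Such a round may fail on some $X$. But a failure loses no progress, and a few extra rounds make up for it.

\begin{theorem}[Low degree]\label{thm:cheap}
One can construct in time $\Lambda^{O(1)}$ a family $\cW^*$ of weights, with entries at most $\Lambda^{O(1)}$, that has the following property. Let $P$ be ready for $\cX$, and have degree at most $K^5$ in $\x_X$ for every $X\in\cX$. Then some sequence in $\cW\times\cW^*\times\cW$ settles $\cX$.
\end{theorem}

\begin{proof}
\emph{The family.} Let $N:=K^{161}$ and fix a prime $p'$ with $N^3<p'<2N^3$. A \emph{small weight} is a vector
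\[
u=\big(\alpha^{(a\bmod q)}\bmod p'\big)_{a\in[n]},
\]
where $q$ is one of the first $N$ primes and $0\le\alpha<p'$. Note that $q\le N^2$. Put
\[
j:=3+\lceil2\log s/\log K\rceil,\qquad T:=j+\log m,\qquad M:=K^5p' .
\]
Let $\cW^*$ consist of all $\sum_{i=1}^TM^{T-i}u^{(i)}$, where the $u^{(i)}$ are small weights. Its size and its entries are at most $K^{O(T)}=\Lambda^{O(1)}$.

Let $v\in\Z^n$ be nonzero with $\|v\|_1\le K^7$, and choose $q$ and $\alpha$ uniformly. A difference of two distinct indices has at most $\log s\le K$ prime factors. So at most $K^{15}$ primes $q$ identify two indices on which $v$ is nonzero. For any other $q$, the polynomial $\sum_av_a\alpha^{(a\bmod q)}$ in $\alpha$ is nonzero modulo $p'$ and has degree less than $N^2$. Hence
\begin{equation}\label{eqn:small}
\Pr[u(v)=0]\le(K^{15}+1)/N\le K^{-145}.
\end{equation}

\emph{The rounds.} Use the first weight as in Lemma \ref{lem:ends}(1), and call the result $P'$. Choose small weights $u^{(1)},\ldots,u^{(T)}$ independently at random. Fix $X\in\cX$, and define
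\[
V^0:=V_X(P'),\qquad V^i:=\ini_{u^{(i)}}V^{i-1},\qquad E^i:=\text{the support of }V^i .
\]
Then $E^0\supseteq E^1\supseteq\cdots$ and $|\cK_1(E^0)|\le K^{18}$.

Each pair $(E^i,u^{(i)})$ satisfies hypothesis (a) of Theorem \ref{thm:pieces}. To see this, let $Y$ be a union of blocks of $X$. Put $U^0:=V_Y(P')$ and $U^i:=\ini_{u^{(i)}}U^{i-1}$. We have $V^0\subseteq U^0\otimes\F[\x_{X\setminus Y}]$. By Lemma \ref{lem:initial} and induction, $V^i\subseteq U^i\otimes\F[\x_{X\setminus Y}]$, and $u^{(i)}$ takes at most $\dim U^0\le K$ values on the support of $U^i$.

Start with $r=1$. While $r<m$, call round $i$ a \emph{success} if $u^{(i)}$ is injective on $\cK_{2r}(E^{i-1})-\cK_{2r}(E^{i-1})$, and a \emph{failure} otherwise. Double $r$ after each success. The bound $|\cK_r(E^i)|\le K^{18}$ is maintained, by Theorem \ref{thm:pieces} after a success and by $E^i\subseteq E^{i-1}$ after a failure.

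By \eqref{eqn:power}, a success requires $u^{(i)}(v)\ne0$ for at most $(K^{36})^4=K^{144}$ nonzero vectors $v$. These are determined by the earlier rounds, and each has $\|v\|_1\le8K^5\le K^7$. By \eqref{eqn:small}, the conditional probability of a failure is at most $1/K$. If $r<m$ at the end, then at least $j$ rounds failed. This has probability at most
\[
2^TK^{-j}=m(2/K)^j\le K^{1-j/2}<1/s .
\]
Since $|\cX|\le s$, some choice of the $u^{(i)}$ reaches $r=m$ for every $X$. For this choice, Theorem \ref{thm:pieces} gives $|E^T|\le K^{21}$ for every $X$.

\emph{Combining the rounds.} Let $w:=\sum_iM^{T-i}u^{(i)}\in\cW^*$. On $E^0$ each $u^{(i)}$ takes values in $[0,M)$. So $w$ orders $E^0$ lexicographically by $(u^{(1)},\ldots,u^{(T)})$. Hence $\ini_wf=\ini_{u^{(T)}}\cdots\ini_{u^{(1)}}f\in V^T$ for every nonzero $f\in V^0$. By Lemma \ref{lem:initial},
\[
V_X(\ini_wP')\subseteq\ini_wV^0\subseteq V^T .
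\]
Thus $\ini_wP'$ has at most $K^{21}$ patterns on every $X$. Lemma \ref{lem:ends}(2) supplies the third weight.
\end{proof}

\subsection{Lowering the degree by a shift}

For $P\ne0$, let $\sh P$ be the nonzero homogeneous part of least degree of $P(\x+\one)$. The following lemma restates two known facts about sparse polynomials. A shift creates a monomial of logarithmic support (see \cite{ASS13,For15}), and the multiplicity of a root with nonzero coordinates is less than the sparsity (Haj\'os's lemma).

\begin{lemma}[Shift]\label{lem:shift}
Passing from $P$ to $\sh P$ increases neither $\rk_Y$ nor the degree in $\x_Y$, for any $Y$. If $P$ has at most $L$ patterns on $X$, then the degree of $\sh P$ in $\x_X$ is
\begin{enumerate}
\item at most $\delta\log L$, if $P$ has individual degrees at most $\delta$;
\item less than $L$, if $\ch(\F)$ is zero or greater than $s$.
\end{enumerate}
\emph{(Proof in Appendix \ref{app:level})}
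\end{lemma}

\section{Assembling the hitting-set}\label{sec:hitting}

The polynomial $\ini_wP$ is a coefficient, with respect to a new variable $t$, of $P(t^{w_1}x_1,\ldots,t^{w_n}x_n)$. Similarly, $\sh P$ is a coefficient of $P(\one+t\x)$. Call either operation a \emph{step}. A \emph{schedule} is a list that specifies, for each step, either a shift or a family of allowed weights.

\begin{lemma}[From steps to points]\label{lem:points}
Consider a schedule of $R$ steps, whose families have size and entries at most $Q\ge s$. In time $Q^{O(R)}$ one can construct a set that hits every nonzero $P$ which some choice of weights in the schedule reduces to a single term.
\end{lemma}

\begin{proof}
Fix a choice of weights, and let $\phi_i(t_i,\x)$ be the substitution of step $i$. By induction on $R$, the final polynomial is the coefficient of a monomial in $t_1,\ldots,t_R$ in
\[
P\big(\phi_1(t_1,\phi_2(t_2,\ldots\phi_R(t_R,\x)\ldots))\big).
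\]
If that coefficient is a single term, it does not vanish at $\x=\one$. Setting $\x=\one$ then leaves a nonzero polynomial in $t_1,\ldots,t_R$ of individual degree at most $sQ$. It is nonzero somewhere on $A^R$, for any set $A$ of $sQ+1$ field elements. If $\F$ is too small, a suitable extension can be found by exhaustive search in time $\poly(Q)$.

Output the points $\phi_1(t_1,\ldots\phi_R(t_R,\one)\ldots)$, for all choices of weights and all $(t_1,\ldots,t_R)\in A^R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lem:formula}, it is enough to hit every nonzero $P\in\cC(H,\kappa,s)$. View each $\cP_{h-1}$ as a level, with blocks from $\cP_h$.

By definition, $P$ is ready for $\cP_{H-1}$. Settle this level by Theorem \ref{thm:level}. The result has at most $\kappa\le s$ patterns on each part of $\cP_{H-1}$, and no rank has increased. So it is ready for the next level up. Continue in this way until $\cP_0=\{[n]\}$ is settled. Since $\rk_{[n]}$ equals $1$ for every nonzero polynomial, a single term remains.

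The schedule consists of $O(H\rho)$ weights from $\cW$, and does not depend on the partitions. Lemma \ref{lem:points} gives a hitting-set for $\cC(H,\kappa,s)$ in time $s^{O(H\rho)}$. \qed

\subsection{Proof of Theorem \ref{thm:fanin}}

Let $P\in\cC(H,\kappa,s)$ be the nonzero polynomial computed by the formula. No step increases a rank or an individual degree. Say that the current polynomial is \emph{$h$-good} if its individual degrees are at most $\kappa$, and it has at most $\kappa$ patterns on each part of $\cP_h$.

A shift may create many new patterns, so we first explain how to repair this. Let $\cP_h^\circ$ be the level whose sets are the parts of $\cP_h$, with singletons as blocks. Suppose there are at most $\kappa$ patterns on each part of $\cP_h$. By \eqref{eqn:rank-patterns}, every subset of such a part has rank at most $\kappa$, and this persists under all later steps. A singleton never has more than $s+1$ patterns. So the polynomial stays ready for $\cP_h^\circ$, even after a shift.

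\emph{Base case ($h=H$).} By Lemma \ref{lem:hash}, take $w\in\cW$ injective on the patterns of each part of $\cP_H$. By \eqref{eqn:narrow}, $\ini_wP$ has at most $\kappa$ patterns on each such part. If $\D$ is odd, then $P$ is multilinear, and $\ini_wP$ is $H$-good. Otherwise, shift. By Lemma \ref{lem:shift}(2), the degree on each part of $\cP_H$ becomes less than $\kappa$. Settle $\cP_H^\circ$ by Theorem \ref{thm:cheap}. The result is $H$-good.

\emph{Induction ($h$ to $h-1$).} Given an $h$-good polynomial, do the following.
\begin{enumerate}
\item Apply Lemma \ref{lem:ends}(1) to the level $\cP_{h-1}$. At most $2^{K^4}$ patterns remain on each of its parts.
\item Shift. By Lemma \ref{lem:shift}(1), the degree on each part of $\cP_{h-1}$, and hence on each part of $\cP_h$, is now at most $\kappa K^4\le K^5$.
\item Settle $\cP_h^\circ$ by Theorem \ref{thm:cheap}. The polynomial is again ready for $\cP_{h-1}$.
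\item Settle $\cP_{h-1}$ by Theorem \ref{thm:cheap}.
\end{enumerate}
The result is $(h-1)$-good. For $h=1$ it is a single term, as before.

For each parity of $\D$ this is a fixed schedule of $O(H)$ steps, with families $\cW$ and $\cW^*$. Lemma \ref{lem:points} gives a hitting-set in time $\Lambda^{O(H)}$, and \eqref{eqn:Lambda} completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:powers}}

Let $\cP_1$ be the given partition, and let $\cP_2$ consist of singletons. A union of parts of $\cP_1$ has rank at most the top fanin. For $Y\subseteq X_j$, write $f_{i,j}=g_i(\x_Y)+g'_i(\x_{X_j\setminus Y})$. By the binomial theorem, $V_Y$ lies in the span of the powers $g_i^b$ with $0\le b\le e_{i,j}$. So all the ranks, and the degree, are at most some $s'=s^{O(1)}$. The polynomial therefore lies in $\cC(2,s',s')$, which the proof of Theorem \ref{thm:main} hits in time $s^{O(\log\log s)}$. \qed

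\section{Conclusion}

Low rank across all unions of blocks forces a monomial to be isolated in $O(\log\log s)$ rounds, and the weights need not know the blocks. Two questions remain. The first is whether constant-depth formulas of $\Sigma$-fanin $s^{\Omega(1)}$ have polynomial time hitting-sets. Our results do not decide this even for $\D=3$. The second is whether the layers can be treated simultaneously, so as to remove the factor $H$ from the exponent. For the whole class $\cC(H,\kappa,s)$ this would improve the hitting-sets for general ROABPs, which lie in that class with $H=\lceil\log n\rceil$.

\appendix

\section{Deferred proofs of Section \ref{sec:basics}}\label{app:basics}

\subsection{Proof of Lemma \ref{lem:initial}}

Let $V_{\ge\omega}$ be the subspace of those $f\in V$ all of whose monomials have weight at least $\omega$. Extracting the terms of weight $\omega$ is a linear map on $V_{\ge\omega}$, with kernel $V_{\ge\omega+1}$. The space $\ini_wV$ is the direct sum of the images of these maps. Their dimensions add up to $\dim V$, so at most $\dim V$ of them are nonzero. This proves the first two claims.

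For the third, write $P=\sum_ef_e(\x_Y)\x^e$ with all $f_e\in V$. Then $\ini_wP$ is the sum of $(\ini_wf_e)\,\x^e$ over those $e$ for which this polynomial has the least weight. \qed

\subsection{Proof of Lemma \ref{lem:hash}}

There are at most $s\cdot s^{576}$ nonzero differences $v$ of two vectors from the same set. Their entries have absolute value at most $4s<p$. So each $\sum_av_a\alpha^a$ is a nonzero polynomial in $\alpha$ modulo $p$, with at most $n\le s$ roots. As $p>s^{578}$, some $\alpha$ is a root of none of them. The corresponding weight has $w(v)\ne0$ for all these $v$. \qed

\subsection{Proof of Lemma \ref{lem:formula}}

The degree is at most the number of inputs, and so at most $s$. Let $G\in\{H-1,H\}$ be the number of $\Pi$-layers that are required to respect a partition. For $h\le G$, let $\cP_h$ be the common refinement of the partitions of the first $h$ such layers. If $G=H-1$, put $\cP_H:=\cP_G$. This adds no cuts except possibly $\emptyset$ and $[n]$, which have rank one. Two facts follow from the definitions, for $h\le G$:
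\begin{itemize}
\item a gate below the $h$-th $\Pi$-layer has all its variables in one part of $\cP_h$;
\item for $X\in\cP_h$, a gate in one of the first $h$ product layers has at most one child that involves a variable of $X$.
\end{itemize}

Let $1\le h\le G$, let $X\in\cP_{h-1}$, and let $Y$ be a union of blocks of $X$. Consider the gates $g$ of the $h$-th $\Pi$-layer that involve a variable of $X$. By the second fact, the paths from the top to these gates branch only at $\Sigma$-gates. So there are at most $\min\{k^h,s-1\}$ of them. By the first fact, each factors as $g=g'(\x_Y)\,g''(\x_{X\setminus Y})$. Let $V$ be spanned by $1$ and all the $g'$. Then $\dim V\le\kappa$.

Every gate of the $h$-th $\Pi$-layer computes an element of $V\otimes\F[\x_{[n]\setminus Y}]$. This property passes upwards through a sum by linearity. It passes through a product because all children but at most one are free of $\x_X$. So it holds at the top, and $\rk_Y\le\kappa$.

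Finally, let $X\in\cP_G$. Each gate of the last $\Sigma$-layer is a linear combination of monomials, each having its variables either all inside $X$ or all outside $X$. Let $V$ be spanned by $1$ and the monomials of the first kind. These are at most $s$ monomials in total. The same upward induction gives $V_X\subseteq V$, so there are at most $s$ patterns on $X$. \qed

\section{Deferred proof of Section \ref{sec:level}}\label{app:level}

\subsection{Proof of Lemma \ref{lem:shift}}

Translation by $\one$ maps $V_Y(P)$ onto $V_Y(P(\x+\one))$ and preserves the degree in $\x_Y$. Taking the part of least degree is taking the initial form for the all-one weight. By Lemma \ref{lem:initial}, the ranks do not increase, and
\[
V_X(\sh P)\subseteq\mathrm{span}_\F\{\sh f\mid 0\ne f\in V_X(P)\}.
\]
It remains to bound $\deg\sh f$ for a nonzero $f$ with at most $L$ terms.

(1) We show, by induction on the number of variables, that $f(\x+\one)$ has a monomial involving at most $\log L$ variables. Such a monomial has degree at most $\delta\log L$. The claim is trivial for constants. Write $f=\sum_ix_1^if_i(\x')$. If only one $f_i$ is nonzero, then the terms of $f(\x+\one)$ free of $x_1$ form $f_i(\x'+\one)$, and induction applies. Otherwise some nonzero $f_i$ has at most $L/2$ terms. By induction, $f_i(\x'+\one)$ has a monomial $\mu$ on at most $\log L-1$ variables. The coefficient of $\mu$ in $f(x_1,\x'+\one)$ is a nonzero polynomial in $x_1$, and it stays nonzero when $x_1$ is shifted. So some $x_1^b\mu$ occurs in $f(\x+\one)$.

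(2) The degree of $\sh f$ is the order of vanishing of $f$ at $\one$. Fix $e\in\rmS(f)$. For each other $e'\in\rmS(f)$, choose an index $a$ with $e'_a\ne e_a$, and apply the operator $x_a\,\partial/\partial x_a-e'_a$. It multiplies every monomial by a scalar. The scalar is zero for $\x^{e'}$, and by the assumption on the characteristic it is nonzero for $\x^e$. After at most $L-1$ such operators we obtain a nonzero multiple of $\x^e$, which does not vanish at $\one$. Each operator lowers the order of vanishing by at most one. Hence $\deg\sh f\le L-1$. \qed

\end{document}
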